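\documentclass[preprint,number,sort&compress,12pt]{elsarticle}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\parskip=\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{frontmatter}
\title{Stieltjes transforms and the asymptotic condition number
of B-splines\tnoteref{t1}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\tnotetext[t1]{AMS subject classification: 41A15, 41A44, 65D07}

\begin{abstract}
We determine the asymptotic size of the condition number $\kappa_{k,p}$ of the
B-spline basis of order $k$ in $L^p$, taken over all knot sequences. De Boor
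conjectured that it grows like $2^k$, and Scherer and Shadrin proved the bound
$k2^k$. We show that $\kappa_{k,\infty}\sim 2^{k-3/2}$ and, for every
$1\le p\le\infty$, that $\kappa_{k,p}\sim\gamma_p\,k^{-1/(2p)}2^k$ with an
explicit constant $\gamma_p$. Thus the Bernstein basis is asymptotically the
worst conditioned B-spline basis. In the proof, a Stieltjes transform
turns a spline into a rational function, whose poles at the knots are cancelled
by a Blaschke product. As an application, we find that the best constant in
Favard's interpolation problem is asymptotic to $2^{k-1}\sqrt{\pi/k}$.
\end{abstract}
\end{frontmatter}


\section*{Introduction}

B-splines are the basis in which piecewise polynomials are usually stored and
computed. One reason is that the size of a spline is comparable to the size of
its B-spline coefficients, however the knots are placed. Let $k\ge1$, and let
$\bt=(t_j)$ be a finite or infinite nondecreasing sequence with $t_j<t_{j+k}$.
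We write $N_j$ for the B-spline of order $k$ with knots $t_j,\ldots,t_{j+k}$,
support $I_j=[t_j,t_{j+k}]$ and integral $|I_j|/k$. For real coefficients
$c=(c_j)$ we put
$$
  \|c\|_{p,\bt}=\Bigl(\sum_j\frac{|I_j|}{k}\,|c_j|^p\Bigr)^{1/p},
  \quad 1\le p<\infty,\qquad \|c\|_{\infty,\bt}=\sup_j|c_j|.
$$
The \textit{condition number} $\kappa_{k,p}$ is the smallest constant such that
\begin{equation}\label{eq:cond}
  \kappa_{k,p}^{-1}\,\|c\|_{p,\bt}\le\Bigl\|\sum_j c_jN_j\Bigr\|_{L^p(\R)}
  \le\|c\|_{p,\bt}
\end{equation}
holds for all $\bt$ and $c$. The second inequality is elementary. The growth of
$\kappa_{k,p}$ with the order is a classical problem of spline theory.

De Boor \cite{dB76} proved in 1976 that $\kappa_{k,p}=\mathcal O(k9^k)$, and he
conjectured from numerical evidence that the true growth is $2^k$. Lower bounds
come from the Bernstein basis, which belongs to two knots of multiplicity $k$.
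Lyche \cite{Ly78} showed that its condition number for $p=\infty$ is asymptotic
to $2^{k-3/2}$, and Lyche and Scherer \cite{LS02} found the order
$k^{-1/(2p)}2^k$ for general $p$. However, de Boor \cite{dB90} discovered that
other knots can be worse than the Bernstein knots, so the problem does not
reduce to one about polynomials. Scherer and Shadrin lowered the upper bound to
$k^{1/2}4^k$ in \cite{SS96} and then to
\begin{equation}\label{eq:SS}
  \kappa_{k,p}<k\,2^k,\qquad 1\le p\le\infty,
\end{equation}
in \cite{SS99}. This is the best upper bound known to us. It exceeds the lower
bound by a factor of order $k^{1+1/(2p)}$.

We close this gap in three steps. In Section~2 we prove de Boor's conjecture for
the maximum norm in the explicit form
$$
  \kappa_{k,\infty}\le(1+\tfrac1k)\,2^k+2^{k/2+1},
$$
see Corollary~\ref{cor:sup}. In Section~3 we show that $\kappa_{k,p}$ lies
between two absolute constant multiples of $k^{-1/(2p)}2^k$
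(Theorem~\ref{thm:order}). Sections~4 and~5 lead to our main result,
Theorem~\ref{thm:main}, which states that for every $1\le p\le\infty$
\begin{equation}\label{eq:main}
  \lim_{k\to\infty}\frac{\kappa_{k,p}}{k^{-1/(2p)}\,2^k}=\gamma_p:=
  \frac{2^{-3/2}}{\mu_p}\Bigl(\frac{8}{\pi p}\Bigr)^{1/(2p)}.
\end{equation}
Here $\mu_p=(\frac1\pi\int_0^\pi|\cos\theta|^p\,d\theta)^{1/p}$, and for
$p=\infty$ we put $\mu_\infty=1$ and $\gamma_\infty=2^{-3/2}$. In particular,
$$
  \kappa_{k,1}\sim 2^{k-1}\sqrt{\pi/k},\qquad
  \kappa_{k,2}\sim 2^{k-1/2}(\pi k)^{-1/4},\qquad
  \kappa_{k,\infty}\sim 2^{k-3/2},
$$
where $\sim$ means that the quotient tends to $1$. The Bernstein basis has the
same asymptotics, so the effect found in \cite{dB90} disappears in the limit.
The case $p=1$ gives the asymptotic answer to a question of Favard \cite{Fa40}
and de Boor \cite{dB75}: how small can the $k$-th derivative of an interpolant
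be made, in terms of the $k$-th divided differences of the data? This is
Corollary~\ref{cor:favard}.

Our approach has a parallel in the work of Kloos and St\"ockler \cite{KS14} on the
stability of Gabor systems. They pair an exponential B-spline with a
\textit{totally positive (TP) function of finite type}, whose Fourier transform
is the reciprocal of a polynomial. The transforms of the two functions differ by
a factor which cancels the poles and whose modulus is under control. Stability
bounds can be carried across such a factor, as Janssen and Strohmer \cite{JS02}
had observed. The Zak transform used in \cite{KS14} requires equidistant knots.
For arbitrary knots we use a Stieltjes transform, which maps each
B-spline to the reciprocal of a polynomial by an identity of Curry and
Schoenberg \cite{CS66}. The poles are now cancelled by a Blaschke product and a
power of $1-z^2$, and the modulus of this factor is known exactly on the circle
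with diameter $I_j$. Estimates on this circle take the place of the estimates of
dual functionals on the real line in \cite{dB76,SS96,SS99}.

Section~1 collects the facts on B-splines that we need, together with the lower
bounds. Further background can be found in the monograph \cite{dB01}.


\section{B-splines, dual functionals and the Bernstein basis}

Throughout, $n=k-1$ is the degree, and $C$ denotes absolute constants which may
change from line to line. A spline $s=\sum_jc_jN_j$ is a piecewise polynomial of
degree at most $n$, and it is of class $C^{n-m}$ near a knot of multiplicity
$m$. We use the following classical results.

\begin{theorem}[\cite{CS66}, \cite{dBF73}]\label{thm:basic}\
\begin{itemize}
\item[(i)] For $f\in C^k(I_j)$, the divided difference of $f$ satisfies
$$
  k!\,[t_j,\ldots,t_{j+k}]f=\frac{k}{|I_j|}\int N_j(x)f^{(k)}(x)\,dx .
$$
For distinct knots it suffices that $f^{(k-1)}$ is absolutely continuous.
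\item[(ii)] Let $\bt$ consist of $k$ copies of $-1$, finitely many knots in
$(-1,1)$, and $k$ copies of $1$. Then its B-splines are a basis of the piecewise
polynomials on $(-1,1)$ with the degree, breakpoints and smoothness described
above.
\item[(iii)] Let $\psi(x)=\prod_{i=1}^{n}(x-t_{j+i})$. If $x\in(t_j,t_{j+k})$ is
not a knot, then
$$
  c_j=\frac1{n!}\sum_{r=0}^n(-1)^r\,\psi^{(n-r)}(x)\,s^{(r)}(x).
$$
\end{itemize}
\end{theorem}

We also need the Wallis integrals
$$
  \beta_k=\int_\R(1+r^2)^{-(k+1)/2}\,dr=\int_0^\pi\sin^{k-1}\theta\,d\theta .
$$
They decrease with $k$ and satisfy $\beta_k\beta_{k+1}=2\pi/k$ and
$\beta_{k+2}=\frac k{k+1}\beta_k$. Hence
\begin{equation}\label{eq:wallis}
  1\le\frac{k\beta_k^2}{2\pi}\le1+\frac1k .
\end{equation}

The order of the next lower bound is known from \cite{Ly78,LS02}. We include the
computation because we need the constant for every $p$.

\begin{proposition}\label{prop:lower}
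For all $k\ge1$ and $1\le p\le\infty$ we have
$\kappa_{k,p}\ge C^{-1}k^{-1/(2p)}2^k$. For fixed $p$ and $k\to\infty$ we have
$\kappa_{k,p}\ge(\gamma_p-o(1))\,k^{-1/(2p)}2^k$.
\end{proposition}

\begin{proof}
Let $\bt$ consist of $k$ copies each of $-1$ and $1$. Then $|I_j|=2$ and
$N_j(x)=2^{-n}\binom nj(1+x)^j(1-x)^{n-j}$ on $[-1,1]$, for $0\le j\le n$. Fix
$\alpha\in[-\frac12,\frac12]$, and let $P$ be the monic multiple of the Jacobi
polynomial $P_n^{(\alpha,\alpha)}$, restricted to $[-1,1]$. By
\cite[(4.3.2), (4.21.6)]{Sz75} and Stirling's formula, its coefficients satisfy
\begin{equation}\label{eq:jacobi}
  |c_j|=2^n\,\frac{\binom{n+\alpha}{j}\binom{n+\alpha}{n-j}}
  {\binom nj\binom{2n+2\alpha}{n}}
  =(\sqrt2+o(1))\,e^{-(2j-n)^2/(2k)},
\end{equation}
uniformly for $|2j-n|\le L\sqrt k$, where $L$ is any fixed number.

For $\alpha=-\frac12$ we obtain the monic Chebyshev polynomial, with
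$\|P\|_\infty=2^{2-k}$. This gives the second assertion for $p=\infty$.
Moreover, for large $k$ at least $\frac12\sqrt k$ coefficients have modulus at
least $\frac12$. Then $\|c\|_{p,\bt}\ge\frac12k^{-1/(2p)}$ and
$\|P\|_p\le2^{3-k}$ for all $p$. Together with $\kappa_{k,p}\ge1$, this proves
the first assertion.

For $p<\infty$ we take $\alpha=\frac1p-\frac12$. By
\cite[Theorems 7.32.2 and 8.21.8]{Sz75}, the functions
$$
  2^{n-1}(2\sin\theta)^{1/p}P(\cos\theta)
  -\cos\bigl((n+\tfrac1p)\theta-\tfrac\pi{2p}\bigr)
$$
are uniformly bounded on $(0,\pi)$ and tend to $0$ pointwise. Therefore
$\|P\|_p\sim2^{2-k}(\pi/2)^{1/p}\mu_p$. Summing \eqref{eq:jacobi} and letting
$L\to\infty$, we get
$\|c\|_{p,\bt}\ge(\sqrt2-o(1))(2\pi/(pk))^{1/(2p)}$. The quotient of these two
expressions is the required bound.
\end{proof}


\section{Stieltjes transform of splines and TP functions of finite type}

For an integrable function $f$ with compact support, we define the Stieltjes
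transform
$$
  \mathcal Sf(z)=\int_\R\frac{f(x)}{(z-x)^{k+1}}\,dx,\qquad z\in\C\setminus\R .
$$
Theorem~\ref{thm:basic}(i), applied to the function $x\mapsto(z-x)^{-1}$, gives
the identity
\begin{equation}\label{eq:CS}
  \mathcal SN_j(z)=\frac{|I_j|}{k}\prod_{i=0}^k(z-t_{j+i})^{-1}
\end{equation}
of Curry and Schoenberg \cite{CS66}. For $z=-1/(2\pi\mathrm i\omega)$ the product
equals $z^{-k-1}\prod_i(1+2\pi\mathrm i\omega t_{j+i})^{-1}$. Up to the power of
$z$, this is the Fourier transform of a TP function of finite type, whose
parameters are the reciprocals of the nonzero knots.

We estimate one coefficient $c_j$ at a time, in the following \textit{local
setting}. An increasing affine change of variable does not alter the
coefficients, so we assume that $I_j=[-1,1]$. We write
$$
  -1\le\tau_1\le\cdots\le\tau_n\le1,\qquad\tau_i=t_{j+i},
$$
for the inner knots of $N_j$. We replace $s$ by $0$ outside $[-1,1]$, so that
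$\|s\|_p$ is the norm in $L^p(-1,1)$, and we put $F=\mathcal Ss$. Finally, let
$$
  \psi(z)=\prod_{i=1}^n(z-\tau_i),\qquad\psi^*(z)=\prod_{i=1}^n(1-\tau_iz),
  \qquad B=\psi/\psi^* .
$$
Then $B$ is a finite Blaschke product, to which a knot $\tau_i=\pm1$ contributes
the constant factor $\mp1$. The next theorem resembles the
factorization of the Zak transform in \cite[Section 3]{KS14}.

\begin{theorem}\label{thm:factor}
In the local setting, the function
$$
  H(z)=(1-z^2)^kB(z)F(z)
$$
is rational and has no poles in $|z|\le1$. We have
\begin{equation}\label{eq:factor}
  \psi(z)F(z)=\frac{\psi^*(z)}{(1-z^2)^k}\,H(z),
\end{equation}
and for every $\xi\in(-1,1)$
\begin{equation}\label{eq:coeff}
  c_j=-\frac k{2\pi}\int_\R(\psi F)(\xi+\mathrm iy)\,dy .
\end{equation}
\end{theorem}

\begin{proof}
Put $\tau_i=-1$ for $i\le0$ and $\tau_i=1$ for $i\ge k$. For each $l$ with
$\tau_l<\tau_{l+k}$, let $\tilde N_l$ be the B-spline with knots
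$\tau_l,\ldots,\tau_{l+k}$. By Theorem~\ref{thm:basic}(ii) we have
$s=\sum_l\tilde c_l\tilde N_l$ on $(-1,1)$, and by part (iii) we have
$\tilde c_0=c_j$. Now \eqref{eq:CS} yields
$$
  F(z)=\sum_l\frac{\tau_{l+k}-\tau_l}{k}\,\frac{\tilde c_l}{\omega_l(z)},
  \qquad\omega_l(z)=\prod_{i=l}^{l+k}(z-\tau_i).
$$
The poles of $F$ at $\pm1$ have order at most $k$. All other poles are knots in
$(-1,1)$, and their order is at most the multiplicity of the knot. They are
therefore cancelled by the zeros of $B$. This proves the first assertion, and
\eqref{eq:factor} is the definition of $H$.

Each quotient $\psi/\omega_l$ is $\mathcal O(|z|^{-2})$ at infinity. For $l<0$
its only pole is $-1$, and for $l>0$ its only pole is $1$. In both cases its
integral over the line $\mathrm{Re}\,z=\xi$ vanishes, since the contour can be
closed on the side without poles. For $l=0$ the quotient is $(z^2-1)^{-1}$, and
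its integral with respect to $y$ is $-\pi$. This gives \eqref{eq:coeff}.
\end{proof}

The conjecture for the maximum norm now follows from the maximum principle.

\begin{corollary}\label{cor:sup}
For all $k\ge1$ we have $\kappa_{k,\infty}\le(1+\frac1k)\,2^k+2^{k/2+1}$.
\end{corollary}

\begin{proof}
We work in the local setting with $\|s\|_\infty\le1$. For
$y=\mathrm{Im}\,z\ne0$, the definition of $F$ gives
$|F(z)|\le\beta_k|y|^{-k}$. On the unit circle we have $|1-z^2|=2|y|$ and
$|B|=1$. Hence $|H|\le2^k\beta_k$ on the circle, and so in the whole disc.

Both $|\psi(\mathrm iy)|$ and $|\psi^*(\mathrm iy)|$ are at most $(1+y^2)^{n/2}$.
We take $\xi=0$ in \eqref{eq:coeff}. By \eqref{eq:factor} and \eqref{eq:wallis},
the range $|y|\le1$ contributes at most
$$
  \frac k{2\pi}\,2^k\beta_k\int_\R(1+y^2)^{-(k+1)/2}\,dy\le(1+\tfrac1k)\,2^k .
$$
For $|y|>1$ we use $|F(\mathrm iy)|\le2|y|^{-k-1}$ and substitute $r=1/|y|$.
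This range contributes at most
$$
  \frac{2k}\pi\int_0^1(1+r^2)^{n/2}\,dr\le\frac{2k}\pi\int_0^1(1+r)^{n/2}\,dr
  \le\frac4\pi\,2^{(k+1)/2},
$$
which is less than $2^{k/2+1}$.
\end{proof}

For finite $p$ we need bounds in terms of $\|s\|_1$, also on domains slightly
smaller than the disc. For $0\le\delta\le\frac1{10}$ consider the lens
$$
  \Omega_\delta=\Bigl\{|z|<1\ \Big|\
  \bigl|\arg\tfrac{1+z}{1-z}\bigr|<\tfrac\pi2-\delta\Bigr\}.
$$
It is the intersection of the two discs with centres $\pm\mathrm i\tan\delta$
and radius $R=1/\cos\delta$, and it contains the disc $|z|<1-\delta$. At a
nonreal boundary point $z$, the triangle with vertices $-1,1,z$ has the angle
$\frac\pi2+\delta$. Computing its area in two ways, we find
\begin{equation}\label{eq:lens}
  |1-z^2|=2R\,|\mathrm{Im}\,z|,\qquad z\in\partial\Omega_\delta .
\end{equation}
The function
$$
  \Lambda(z)=\tanh(\nu\artanh z),\qquad\nu=\frac\pi{\pi-2\delta},
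$$
maps $\Omega_\delta$ conformally onto the unit disc. It extends continuously to
the boundary, with $\Lambda(\pm1)=\pm1$. Therefore
$$
  B_\delta(z)=\prod_{i=1}^n
  \frac{\Lambda(z)-\Lambda(\tau_i)}{1-\Lambda(\tau_i)\Lambda(z)}
$$
has the same zeros as $B$ and has modulus $1$ on $\partial\Omega_\delta$. Note
that $\Omega_0$ is the unit disc and $B_0=B$.

\begin{lemma}\label{lem:lens}
Let $\Gamma_\delta$ be the upper boundary arc of $\Omega_\delta$. Then
\begin{equation}\label{eq:arc}
  \int_{\Gamma_\delta}(\mathrm{Im}\,z)^{k+1}|F(z)|\,|dz|\le2R\,\beta_k\|s\|_1,
\end{equation}
and for $z\in\Omega_\delta$
\begin{equation}\label{eq:cauchy}
  \bigl|(1-z^2)^{k+1}(B_\delta F)(z)\bigr|\le
  \frac{(2R)^{k+2}\beta_k\|s\|_1}{\pi\,\mathrm{dist}(z,\partial\Omega_\delta)} .
\end{equation}
In particular,
\begin{equation}\label{eq:Hbound}
  |H(z)|\le2^{k+1}\beta_k\,(1-|z|)^{-2}\,\|s\|_1,\qquad|z|<1.
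\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in(-1,1)$, and let $z_0$ be the centre of the circle containing
$\Gamma_\delta$. Then $|x-z_0|<R$. The derivative of $\vartheta=\arg(z-x)$ with
respect to arc length on $\Gamma_\delta$ is
$$
  \frac{\mathrm{Re}\bigl((z-x)\overline{(z-z_0)}\bigr)}{R\,|z-x|^2}
  =\frac{|z-x|^2+R^2-|x-z_0|^2}{2R\,|z-x|^2}\ge\frac1{2R}.
$$
Consequently,
$$
  \int_{\Gamma_\delta}\Bigl(\frac{\mathrm{Im}\,z}{|z-x|}\Bigr)^{k+1}|dz|
  \le2R\int_0^\pi\sin^{k+1}\vartheta\,d\vartheta\le2R\,\beta_k .
$$
Integration against $|s(x)|$ gives \eqref{eq:arc}. By symmetry, the same bound
holds on the lower arc. The function $(1-z^2)^{k+1}B_\delta F$ is holomorphic in
$\Omega_\delta$ and continuous on the closure, so \eqref{eq:cauchy} follows from
Cauchy's formula and \eqref{eq:lens}. For $\delta=0$ we obtain
\eqref{eq:Hbound}, because $|1-z^2|\ge1-|z|$.
\end{proof}


\section{Coefficient bounds for arbitrary knots}

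In this section we show that a coefficient can be of order $2^k$ only if about
half of the inner knots are close to each end of the support. We then show that
few overlapping B-splines have this property.

Let $\ell(d)=d\log(e/d)$ for $0<d\le1$ and $\ell(0)=0$. This function is
increasing, and $d\le\ell(d)\le1$. In the local setting we define
$$
  T=\sum_{i=1}^n\tau_i,\qquad D=\sum_{i=1}^n\ell(1-|\tau_i|),\qquad
  \Delta=\frac{|T|+D}{\sqrt k}.
$$
Thus $T$ measures the imbalance of the knots, and $D$ measures their distance
from the endpoints. The logarithm in $\ell$ will matter only in
Lemma~\ref{lem:shift}. When $j$ varies, we write $T_j,D_j,\Delta_j$ for these
numbers, each computed after mapping $I_j$ onto $[-1,1]$.

\begin{theorem}\label{thm:local}
Let $k\ge100$. In the local setting we have
$$
  |c_j|\le C\,2^k\,e^{-\Delta/200}\,\|s\|_1 .
$$
\end{theorem}

\begin{proof}
We first obtain the decay in $D$. Let $\delta=k^{-1/2}$, so that $R^{k+2}\le C$.
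The quotient $g=B/B_\delta$ is holomorphic and has no zeros in $\Omega_\delta$.
It is continuous on the closure, and $|g|\le1$ on the boundary. Hence $-\log|g|$
is a nonnegative harmonic function, with
$$
  -\log|g(0)|=\sum_{i=1}^n\log\frac{\Lambda(\tau_i)}{\tau_i}.
$$
Here $\Lambda(\tau)/\tau$ means $\nu$ for $\tau=0$, and all terms are
nonnegative.

Consider a knot $\tau$ with $d=1-|\tau|\ge1/k$, and put
$w=2\artanh|\tau|=\log\frac{2-d}d$. The inequality $x/\sinh x\ge(1+x)e^{-x}$ for
$x>0$ gives
$$
  \log\frac{\Lambda(\tau)}\tau=\int_1^\nu\frac{w}{\sinh(rw)}\,dr
  \ge\frac{(\nu-1)w}{\sinh(\nu w)}\ge\frac{2\delta}\pi\,(1+w)\,e^{-\nu w},
$$
and by continuity the resulting bound also holds for $\tau=0$. We have
$1+w\ge\log(e/d)$, $e^{-w}\ge d/2$ and $(\nu-1)w\le\delta\log(2k)\le1$. So the
last expression is at least $\delta\,\ell(d)/(\pi e)$. The knots with $d<1/k$
contribute at most $\log(ek)$ to $D$. It follows that
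$$
  -\log|g(0)|\ge\frac D{9\sqrt k}-1 .
$$
Harnack's inequality in the disc $|z|<0.9$ shows that $|g(z)|\le|g(0)|^{1/17}$
for $|z|\le0.8$. Since $H=g\,(1-z^2)^kB_\delta F$, we conclude from
\eqref{eq:cauchy} that
\begin{equation}\label{eq:HD}
  |H(z)|\le C\,2^k\beta_k\,e^{-D/(200\sqrt k)}\,\|s\|_1,\qquad|z|\le0.8 .
\end{equation}

Next we obtain the decay in $T$. In \eqref{eq:coeff} we choose
$\xi=\pm k^{-1/2}$ with $\xi T\ge0$. Let $z=\xi+\mathrm iy$ and $|y|\le\frac34$.
Then $|z|\le0.8$, and
\begin{align*}
  |1-\tau_iz|^2&\le1+|z|^2-2\tau_i\xi
  \le(1+|z|^2)\exp\Bigl(-\frac{2\tau_i\xi}{1+|z|^2}\Bigr),\\
  |1-z^2|^2&=(1+|z|^2)^2-4\xi^2\ge(1+|z|^2)^2\,(1-\tfrac4k).
\end{align*}
Therefore
$$
  \frac{|\psi^*(z)|}{|1-z^2|^k}\le C\,e^{-|T|/(2\sqrt k)}\,(1+y^2)^{-(k+1)/2}.
$$
By \eqref{eq:factor}, \eqref{eq:HD} and \eqref{eq:wallis}, the range
$|y|\le\frac34$ contributes at most $C2^ke^{-\Delta/200}\|s\|_1$ to
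\eqref{eq:coeff}.

Finally, for $|\xi|\le0.1$ and $|y|\ge\frac34$ we have $|z-\tau_i|\le1.8\,|y|$
and $|F(z)|\le|y|^{-k-1}\|s\|_1$. Hence
\begin{equation}\label{eq:tail}
  k\int_{|y|\ge3/4}|(\psi F)(\xi+\mathrm iy)|\,dy\le C\,k\,(1.8)^k\,\|s\|_1 .
\end{equation}
Since $\Delta\le2\sqrt k$, this is also at most $C2^ke^{-\Delta/200}\|s\|_1$.
\end{proof}

In order to sum these bounds, we count the indices with small $\Delta_j$.

\begin{lemma}\label{lem:count}
Let $\lambda\ge1$.
\begin{itemize}
\item[(i)] If $|T|+D\le\lambda$ and $0<\eta<1$, then each of the intervals
$[-1,-1+\eta)$ and $(1-\eta,1]$ contains at least
$\frac k2-(1+\frac1\eta)\lambda$ of the knots $\tau_1,\ldots,\tau_n$.
\item[(ii)] Among any $k$ consecutive indices $j$, at most $100\lambda$ satisfy
$|T_j|+D_j\le\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $n_-$ and $n_+$ be the numbers of knots in the two intervals, and let
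$n_0=n-n_--n_+$. Then $n_0\le D/\eta$ and $|n_+-n_-|\le|T|+D+n_0$. So
$2n_\pm\ge k-1-\lambda-2\lambda/\eta$, which proves (i).

(ii) We may assume that $\lambda\le k/100$. Put
$m=\lceil\frac k2-5\lambda\rceil$, so that $m\ge k/3$ and
$1\le k-2m\le10\lambda$. If $|T_j|+D_j\le\lambda$, then (i) with $\eta=\frac14$
shows that the interval $K_j=[t_{j+m},t_{j+k-m}]$ has length at least
$\frac34|I_j|$.

Suppose that two such indices satisfy $k-2m\le j'-j\le m$. Then $K_j$ and
$K_{j'}$ have disjoint interiors, and both lie in $I_j\cap I_{j'}$. This gives
$\frac34(|I_j|+|I_{j'}|)\le\min\{|I_j|,|I_{j'}|\}$, which is impossible. Hence a
block of $m$ consecutive indices contains at most $k-2m$ such indices. Three
blocks cover $k$ consecutive indices, and (ii) follows.
\end{proof}

\begin{theorem}\label{thm:order}
There is an absolute constant $C$ such that
$$
  C^{-1}\,k^{-1/(2p)}\,2^k\le\kappa_{k,p}\le C\,k^{-1/(2p)}\,2^k
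$$
for all $k\ge1$ and $1\le p\le\infty$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:lower}, Corollary~\ref{cor:sup} and \eqref{eq:SS}, it
remains to prove the upper bound for $p<\infty$ and $k\ge100$. Let
$s=\sum_jc_jN_j$ be a spline on $\R$. After rescaling, Theorem~\ref{thm:local}
and H\"older's inequality give
$$
  |I_j|\,|c_j|^p\le(C2^k)^p\,e^{-\Delta_j/200}\int_{I_j}|s|^p .
$$
For fixed $x$, the indices with $t_j<x<t_{j+k}$ lie among $k$ consecutive
integers. Let $L\ge0$ be an integer. By Lemma~\ref{lem:count}(ii), the sum of
$e^{-\Delta_j/200}$ over those of these indices with $\Delta_j\ge L$ is at most
$\sigma(L)\sqrt k$, where
$$
  \sigma(L)=100\sum_{l\ge L}(l+1)\,e^{-l/200}<\infty .
$$
Summation over $j$ yields
\begin{equation}\label{eq:bad}
  \Bigl(\sum_{\Delta_j\ge L}\frac{|I_j|}k\,|c_j|^p\Bigr)^{1/p}
  \le C\,\sigma(L)^{1/p}\,k^{-1/(2p)}\,2^k\,\|s\|_{L^p(\R)} .
\end{equation}
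The case $L=0$ is the assertion.
\end{proof}


\section{Sharp coefficient bounds for nearly Bernstein knots}

Since $\sigma(L)\to0$ as $L\to\infty$, only indices with bounded $\Delta_j$
affect the limit in \eqref{eq:main}. For these we now find the best constant. We
return to the local setting and put
$$
  A_p=\frac{2^{-3/2}}{\mu_p}\Bigl(\frac2\pi\Bigr)^{1/p},\qquad
  J_\eta=[-1+\eta,1-\eta].
$$

\begin{theorem}\label{thm:sharp}
Let $1\le p\le\infty$, $L\ge1$ and $\varepsilon>0$. There exist $\eta\in(0,1)$
and $k_0$ such that
$$
  |c_j|\le2^k\Bigl(A_p\,e^{-T^2/(2k)}\,\|s\|_{L^p(J_\eta)}
  +\varepsilon\,\|s\|_p\Bigr)
$$
whenever $k\ge k_0$ and $\Delta\le L$.
\end{theorem}

The proof expresses $c_j$ as the integral of $s$ against a rapidly oscillating
cosine. The spline turns out to be almost orthogonal to the higher harmonics of
this cosine, and we add these harmonics before applying H\"older's inequality.
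The weight and the harmonics are chosen as in the classical Bernstein--Szeg\H o
asymptotics of polynomials of least norm, cf.\ \cite{Sz75}.

For the rest of this section we fix $L$ and assume that $\Delta\le L$. All
$\mathcal O$- and $o$-terms refer to $k\to\infty$ and are uniform in the knots
and in $s$. A function which depends on $k$ and on the knots is called
\textit{tame} on an interval, if its maximum norm and its Lipschitz constant on
this interval are $\mathcal O(1)$.

Let $h(u)=\sqrt{1-u^2}$. We parametrize the upper unit semicircle by
$z=e^{\mathrm i\theta}=u+\mathrm ih(u)$ and choose a smooth real function $\Psi$
on $(-1,1)$ with
$$
  e^{\mathrm i\Psi(u)}=z^kB(z).
$$
Differentiation gives
\begin{equation}\label{eq:phase}
  \Psi'(u)=-\frac{k+\sqrt k\,v(u)}{h(u)},\qquad
  v(u)=\frac1{\sqrt k}\sum_{i=1}^n\frac{1-\tau_i^2}{1-2\tau_iu+\tau_i^2}.
\end{equation}
We have $1-2\tau_iu+\tau_i^2\ge1-u^2$ and
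\begin{equation}\label{eq:small}
  \sum_{i=1}^n(1-\tau_i^2)\le2D\le2L\sqrt k .
\end{equation}
So $v$ is tame on every compact subinterval of $(-1,1)$. For $y>0$ we normalize
the Stieltjes transform by
\begin{equation}\label{eq:V}
  V(u+\mathrm iy)=\frac{\mathrm i^{k+1}y^k}{\beta_k}\,F(u+\mathrm iy)
  =\frac1{\beta_k}\int s(x)\Bigl(1+\mathrm i\,\frac{x-u}y\Bigr)^{-k-1}
  \frac{dx}y .
\end{equation}
This is the wavelet transform of $s$ with respect to a Cauchy wavelet. The next
lemma makes precise that it detects the frequency $k/y$ at the point $u$.

\begin{lemma}\label{lem:wave}
Fix an integer $m\ge1$ and $\eta\in(0,1)$. Let $a$ be tame on $\R$ and zero
outside $J_\eta$. Put $y(u)=h(u)/m$ and
$$
  G_m=(1+\mathrm iy')^{-1/2}\exp\Bigl(-\frac{v^2}{2(1+\mathrm iy')}\Bigr).
$$
Then
\begin{equation}\label{eq:wave}
  \int V(u+\mathrm iy(u))\,a(u)\,e^{\mathrm im\Psi(u)}\,du
  =\int s\,G_m\,a\,e^{\mathrm im\Psi}\,dx+o(1)\|s\|_1 .
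\end{equation}
If $m\ge2$, then
\begin{equation}\label{eq:harm}
  \int s\,a\,e^{\mathrm im\Psi}\,dx=o(1)\|s\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:wave} equals $\int s(x)K(x)\,dx$, where
$$
  K(x)=\frac1{\beta_k}\int(1+\mathrm ir)^{-k-1}a(u)\,e^{\mathrm im\Psi(u)}
  \frac{du}{y(u)},\qquad r=\frac{x-u}{y(u)} .
$$
Since $|r|\ge|x-u|$, the range $|x-u|>k^{-2/5}$ contributes
$\mathcal O\bigl(\sqrt k\,(1+k^{-4/5})^{-k/2}\bigr)=o(1)$ to $K(x)$. In
particular, if $\mathrm{dist}(x,J_\eta)>k^{-2/5}$, then $K(x)=o(1)$ and
$a(x)=0$.

For the other $x$ and for $|x-u|\le k^{-2/5}$, both $x$ and $u$ lie in
$J_{\eta/2}$ when $k$ is large. We substitute $u=x-y(x)\rho/\sqrt k$, where
$|\rho|\le k^{1/10}/y(x)$. By \eqref{eq:phase} we have
$m\Psi'=-(k+\sqrt k\,v)/y$, and Taylor's formula gives
\begin{align*}
  r&=k^{-1/2}\rho+k^{-1}y'(x)\rho^2+\mathcal O(k^{-6/5}),\\
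  (k+1)\log(1+\mathrm ir)&=\mathrm i\sqrt k\,\rho+\mathrm iy'(x)\rho^2
  +\tfrac12\rho^2+\mathcal O(k^{-1/5}),\\
  m\Psi(u)-m\Psi(x)&=\sqrt k\,\rho+\tfrac12y'(x)\rho^2+v(x)\rho
  +\mathcal O(k^{-1/5}).
\end{align*}
Moreover, $a(u)=a(x)+o(1)$, $y(u)/y(x)=1+o(1)$ and
$\sqrt k\,\beta_k\to\sqrt{2\pi}$. Hence, uniformly in $x$,
$$
  K(x)=\frac{a(x)e^{\mathrm im\Psi(x)}}{\sqrt{2\pi}}
  \int_\R e^{-(1+\mathrm iy'(x))\rho^2/2+\mathrm iv(x)\rho}\,d\rho+o(1).
$$
The integral equals $\sqrt{2\pi}\,G_m(x)$, which proves \eqref{eq:wave}.

Now let $m\ge2$. The points $z=u+\mathrm iy(u)$, $u\in J_\eta$, form a fixed
compact subset of the open upper half of the unit disc. By \eqref{eq:V} and
\eqref{eq:Hbound},
$$
  |V(z)|\le\frac{2\|s\|_1}{(1-|z|)^2\,|B(z)|}\Bigl(\frac{2y}{|1-z^2|}\Bigr)^k .
$$
Since $|1-z^2|^2=(1-|z|^2)^2+4y^2$, the last factor decays exponentially in $k$,
uniformly on this set. On the other hand, \eqref{eq:small} gives
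$$
  |B(z)|^{-2}=\prod_{i=1}^n\Bigl(1+\frac{(1-|z|^2)(1-\tau_i^2)}{|z-\tau_i|^2}
  \Bigr)\le\exp\bigl(2L\sqrt k/y^2\bigr).
$$
So the left-hand side of \eqref{eq:wave} is $o(1)\|s\|_1$. The function $1/G_m$
is tame on $J_\eta$. We may therefore replace $a$ by $a/G_m$, and
\eqref{eq:harm} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
First, we reduce the problem to an estimate of $H(0)$. We take $\xi=0$ in
\eqref{eq:coeff} and discard the range $|y|\ge\frac34$ by \eqref{eq:tail}. For
$|y|\le\frac34$, Cauchy's estimate and \eqref{eq:Hbound} give
$$
  |H(\mathrm iy)-H(0)|\le C\,2^k\beta_k\,|y|\,\|s\|_1 .
$$
The function $W(y)=\psi^*(\mathrm iy)(1+y^2)^{-k}$ satisfies
$|W(y)|\le(1+y^2)^{-(k+1)/2}$, so that $\int|yW(y)|\,dy=\mathcal O(1/k)$. Hence
$$
  c_j=-\frac k{2\pi}\,H(0)\int_{-3/4}^{3/4}W(y)\,dy+o(2^k)\|s\|_1 .
$$
By \eqref{eq:small} we have $\sum_i\tau_i^2=k+\mathcal O(\sqrt k)$. Expanding
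the logarithm of $W$, we find
$$
  W(\rho/\sqrt k)=\exp\bigl(-\mathrm i\rho T/\sqrt k-\rho^2/2\bigr)+o(1),
$$
uniformly for bounded $\rho$. The modulus of the left-hand side is at most
$(1+\rho^2/2)^{-1}$ for all $\rho$. So the integral of $W$ equals
$\sqrt{2\pi/k}\,(e^{-T^2/(2k)}+o(1))$. With \eqref{eq:wallis} and
\eqref{eq:Hbound} we arrive at
\begin{equation}\label{eq:H0}
  |c_j|=e^{-T^2/(2k)}\,\frac{|H(0)|}{\beta_k}+o(2^k)\|s\|_1 .
\end{equation}

Next, we write $H(0)$ as an oscillatory integral of $s$. Let $\varepsilon_1>0$,
$\frac1p+\frac1q=1$ and $\alpha=\frac1p-\frac12$. Choose $r_0\in(0,1)$ with
$r_0^{-5/4}\le1+\varepsilon_1$, and put
$$
  E(z)=(1-z^2)^2\,(1-r_0z^2)^{\alpha-2}.
$$
This function is holomorphic near the closed unit disc, and $E(0)=1$. On the
unit circle we have $|1-r_0z^2|^2=(1-r_0)^2+r_0|1-z^2|^2$. Therefore the function
$b(u)=E(u+\mathrm ih(u))/(\mathrm i\pi h(u))$ satisfies
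\begin{equation}\label{eq:b}
  |b|\le M\,h,\qquad|b|\le(1+\varepsilon_1)\,\frac{2^\alpha}\pi\,h^{\alpha-1},
\end{equation}
where $M$ depends only on $r_0$. Since $s$ is real, the mean value property
gives
$$
  H(0)=\frac1\pi\,\mathrm{Re}\int_0^\pi(HE)(e^{\mathrm i\theta})\,d\theta .
$$
On the upper semicircle, $1-z^2=-2\mathrm ih(u)z$, and hence
$H=-\mathrm i(-2)^k\beta_kVe^{\mathrm i\Psi}$. With $|d\theta|=du/h(u)$ we obtain
$$
  \frac{|H(0)|}{2^k\beta_k}=\Bigl|\mathrm{Re}\int_{-1}^1
  V(u+\mathrm ih(u))\,b(u)\,e^{\mathrm i\Psi(u)}\,du\Bigr| .
$$

Inequality \eqref{eq:arc} with $\delta=0$ states that
$\int_{-1}^1|V(u+\mathrm ih(u))|\,du\le2\|s\|_1$. We fix $\eta\in(0,\frac12)$
with $4M\sqrt\eta\le\varepsilon_1$, and a Lipschitz function $0\le\chi\le1$
which equals $1$ on $J_{2\eta}$ and $0$ outside $J_\eta$. Outside $J_{2\eta}$ we
have $h\le2\sqrt\eta$. By the first bound in \eqref{eq:b}, replacing $b$ by
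$\chi b$ changes the integral by at most $\varepsilon_1\|s\|_1$.

On $J_\eta$, the function $bG_1$ and its reciprocal are tame. So we can write
$bG_1e^{\mathrm i\Psi}=Ue^{\mathrm i\Phi}$, where $U>0$ and the real function
$\Phi-\Psi$ are tame on $J_\eta$. Now \eqref{eq:wave} with $m=1$ yields
\begin{equation}\label{eq:cos}
  \frac{|H(0)|}{2^k\beta_k}\le\Bigl|\int_{J_\eta}s\,\chi\,U\cos\Phi\,dx\Bigr|
  +(\varepsilon_1+o(1))\|s\|_1 .
\end{equation}
Since $v$ is real, we have $|G_1|\le|1+\mathrm ih'|^{-1/2}=h^{1/2}$. The second
bound in \eqref{eq:b} then gives
\begin{equation}\label{eq:U}
  U\le(1+\varepsilon_1)\,\frac{2^\alpha}\pi\,h^{-1/q}.
\end{equation}

Finally, we add the harmonics. Let $|\cdot|_q$ denote the $L^q$-norm of a
$2\pi$-periodic function with respect to $dt/(2\pi)$. There is a trigonometric
polynomial
$$
  Q(t)=\cos t+\sum_{m\ge2}Q_m\cos mt\qquad\text{with}\qquad
  |Q|_q\le\frac{1+\varepsilon_1}{2\mu_p}.
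$$
Indeed, for $p<\infty$ the even function
$|\cos t|^{p-1}\sgn(\cos t)/(2\mu_p^p)$ has mean $0$, first cosine coefficient
$1$ and norm $1/(2\mu_p)$. For $p=\infty$ the same holds for the measure with
masses $\frac\pi2$ at $0$ and $-\frac\pi2$ at $\pi$. We obtain $Q$ by taking a
Fej\'er mean of high order and dividing by its first cosine coefficient.

By \eqref{eq:harm}, applied to $a=\chi Ue^{\mathrm im(\Phi-\Psi)}$, we may
replace $\cos\Phi$ by $Q(\Phi)$ in \eqref{eq:cos}. By \eqref{eq:phase}, the
function $\Phi(\cos\theta)-k\theta$ has Lipschitz constant $\mathcal O(\sqrt k)$
on the interval where $\cos\theta\in J_\eta$. It is thus constant up to
$\mathcal O(k^{-1/2})$ on subintervals of length $2\pi/k$. For $q<\infty$, a
partition into such subintervals shows that
$$
  \int_{J_\eta}|Q(\Phi)|^q\,\frac{dx}h
  =\int_{\cos\theta\in J_\eta}|Q(\Phi(\cos\theta))|^q\,d\theta
  \le\pi\,|Q|_q^q+o(1).
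$$
Together with \eqref{eq:U}, this gives
$$
  \|U\,Q(\Phi)\|_{L^q(J_\eta)}
  \le(1+\varepsilon_1)^2\,\frac{2^\alpha\pi^{1/q}}{2\pi\mu_p}+o(1)
  =(1+\varepsilon_1)^2A_p+o(1).
$$
For $q=\infty$ the same bound follows directly from \eqref{eq:U}. By H\"older's
inequality and $\|s\|_1\le2\|s\|_p$,
$$
  \frac{|H(0)|}{2^k\beta_k}\le(1+\varepsilon_1)^2A_p\,\|s\|_{L^p(J_\eta)}
  +(2\varepsilon_1+o(1))\|s\|_p .
$$
If $\varepsilon_1$ was chosen small enough in terms of $\varepsilon$ and $p$,
the theorem follows from \eqref{eq:H0}.
\end{proof}


\section{Asymptotics of the condition number and of Favard's constant}

We now combine the local bounds and prove the main result.

\begin{theorem}\label{thm:main}
For every $1\le p\le\infty$ we have
$$
  \kappa_{k,p}=(\gamma_p+o(1))\,k^{-1/(2p)}\,2^k,\qquad k\to\infty,
$$
with the constant $\gamma_p$ in \eqref{eq:main}.
\end{theorem}

\begin{proof}
The lower bound is Proposition~\ref{prop:lower}. For $p=\infty$,
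Theorem~\ref{thm:local} applies to the indices with $\Delta_j\ge L$, and
Theorem~\ref{thm:sharp} to the others. They give
$$
  \limsup_{k\to\infty}2^{-k}\kappa_{k,\infty}
  \le\max\{Ce^{-L/200},\ 2^{-3/2}+\varepsilon\}
$$
for all $L\ge1$ and $\varepsilon>0$, as required.

Let $p<\infty$. We fix an integer $L\ge1$ and $\varepsilon>0$, and take $\eta$
from Theorem~\ref{thm:sharp}. Let $I_j^\eta$ be the closed interval with the
same midpoint as $I_j$ and length $(1-\eta)|I_j|$. For large $k$, every spline
$s=\sum_jc_jN_j$ on $\R$ and every index with $\Delta_j<L$ satisfy
$$
  \Bigl(\frac{|I_j|}k\Bigr)^{1/p}|c_j|\le2^k\Bigl(\frac2k\Bigr)^{1/p}
  \Bigl(A_p\,e^{-T_j^2/(2k)}\|s\|_{L^p(I_j^\eta)}
  +\varepsilon\|s\|_{L^p(I_j)}\Bigr).
$$
By Lemma~\ref{lem:count}(ii), almost every $x$ lies in at most $100L\sqrt k$ of
these intervals $I_j$. Let
$\mathcal J(x)=\{j\mid\Delta_j<L,\ x\in I_j^\eta\}$. In Lemma~\ref{lem:shift}
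below we show that
\begin{equation}\label{eq:gauss}
  \sum_{j\in\mathcal J(x)}e^{-pT_j^2/(2k)}\le(1+o(1))\sqrt{\frac{\pi k}{2p}} .
\end{equation}
We apply Minkowski's inequality to the sum over $\Delta_j<L$ and use
\eqref{eq:bad} for the remaining indices. The result is
$$
  \limsup_{k\to\infty}\frac{\kappa_{k,p}}{k^{-1/(2p)}2^k}
  \le A_p\Bigl(\frac{2\pi}p\Bigr)^{1/(2p)}+\varepsilon\,(200L)^{1/p}
  +C\sigma(L)^{1/p}.
$$
The first term equals $\gamma_p$. We let $\varepsilon\to0$ and then
$L\to\infty$.
\end{proof}

\begin{lemma}\label{lem:shift}
For fixed $p<\infty$, $L$ and $\eta$, inequality \eqref{eq:gauss} holds as
$k\to\infty$, uniformly in $x$ and in the knot sequence.
\end{lemma}

\begin{proof}
Let $j<j'$ belong to $\mathcal J(x)$. By Lemma~\ref{lem:count}(i), the number of
knots among $t_{j+1},\ldots,t_{j+n}$ which are at most $x$ is
$\frac k2+\mathcal O(\sqrt k)$. The same holds for $j'$. Since
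$t_{j'}<x<t_{j+k}$, these two numbers differ by $j'-j$. Hence
$j'-j=\mathcal O(\sqrt k)$.

Put $m=\lfloor k/4\rfloor$, and consider the local setting of the index $j$. For
large $k$, the knots $\tau_i$ with $m\le i\le k/3$ are negative, again by
Lemma~\ref{lem:count}(i). Each of them contributes at least $\ell(1+\tau_m)$ to
$D_j\le L\sqrt k$. So $\ell(1+\tau_m)=\mathcal O(k^{-1/2})$. As
$\ell(d)/d\to\infty$ for $d\to0$, this implies $1+\tau_m=o(k^{-1/2})$. In the
same way, $1-\tau_{k-m}=o(k^{-1/2})$, and both statements also hold for the
index $j'$.

For large $k$ we have $j'-j\le m$, and it follows that
$$
  t_{j'}-t_j=o(k^{-1/2})\,|I_j|,\qquad t_{j'+k}-t_{j+k}=o(k^{-1/2})\,|I_{j'}| .
$$
Thus $|I_{j'}|/|I_j|=1+o(k^{-1/2})$, and the affine maps of $I_j$ and $I_{j'}$
onto $[-1,1]$ differ by $o(k^{-1/2})$ on $I_j\cup I_{j'}$. In passing from $T_j$
to $T_{j'}$, we drop $j'-j$ terms equal to $-1+o(k^{-1/2})$, add $j'-j$ terms
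equal to $1+o(k^{-1/2})$, and change each other term by $o(k^{-1/2})$. Therefore
$$
  T_{j'}=T_j+2(j'-j)+o(\sqrt k).
$$

If $\mathcal J(x)$ is not empty, let $j$ be its smallest element. The set has
$\mathcal O(\sqrt k)$ elements, and $r\mapsto e^{-pr^2/2}$ is Lipschitz
continuous. So the sum in \eqref{eq:gauss} is at most
$$
  \sum_{l\in\Z}e^{-p(T_j+2l)^2/(2k)}+o(\sqrt k)
  \le1+\int_\R e^{-2pr^2/k}\,dr+o(\sqrt k).
$$
The integral equals $\sqrt{\pi k/(2p)}$, which proves the lemma.
\end{proof}

We close with the application to interpolation. \textit{Favard's constant}
$K(k)$ is the smallest number with the following property. For all points
$t_1<\cdots<t_{N+k}$ and all real data $f_0(t_i)$ there is an interpolant $f$,
with $f^{(k-1)}$ locally absolutely continuous, such that
$$
  \|f^{(k)}\|_\infty\le K(k)\max_{1\le j\le N}k!\,
  \bigl|[t_j,\ldots,t_{j+k}]f_0\bigr| .
$$
Favard \cite{Fa40} proved that $K(k)$ is finite. De Boor \cite{dB75} showed that
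it grows at least exponentially, and he related it to B-splines by the duality
argument which we recall in the next proof.

\begin{corollary}\label{cor:favard}
Favard's constant satisfies $K(k)\sim2^{k-1}\sqrt{\pi/k}$ as $k\to\infty$.
\end{corollary}

\begin{proof}
Put $M_j=kN_j/|I_j|$ and $d_j=k!\,[t_j,\ldots,t_{j+k}]f_0$. The numbers $d_j$ can
be prescribed arbitrarily. By Theorem~\ref{thm:basic}(i), a function
$g\in L^\infty$ is the $k$-th derivative of an interpolant if and only if
$\int M_jg=d_j$ for all $j$. By the Hahn--Banach theorem, the least norm of such
a function is
$$
  \sup_{a\ne0}\ \frac{\bigl|\sum_ja_jd_j\bigr|}{\bigl\|\sum_ja_jM_j\bigr\|_1}.
$$
The supremum of the numerator over $|d_j|\le1$ is $\sum_j|a_j|=\|c\|_{1,\bt}$,
where $c_j=ka_j/|I_j|$. Hence $K(k)$ is the best constant in \eqref{eq:cond} for
$p=1$ and finite sequences of distinct knots. Finitely supported coefficient
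sequences are dense, and a B-spline depends continuously on its knots as an
element of $L^1$. So $K(k)=\kappa_{k,1}$, and Theorem~\ref{thm:main} applies with
$\gamma_1=\sqrt\pi/2$.
\end{proof}

\begin{remark}
Our argument does not identify the worst knot sequence for a fixed order, which
is the problem discussed in \cite{dB90}. Theorem~\ref{thm:local} does restrict
its shape. If $|c_j|\ge\varepsilon2^k\|s\|_\infty>0$ for a fixed $\varepsilon$,
then $|T_j|+D_j=\mathcal O(\sqrt k)$. By Lemma~\ref{lem:count}(i), all but
$\mathcal O(\sqrt k)$ knots of $N_j$ then lie in two clusters of equal size at
the ends of its support.
\end{remark}


\end{document}
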